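# On the fundamental class of metric manifolds with finite Hausdorff measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study metric spaces of finite Hausdorff $n$-measure which are homeomorphic to a closed $n$-manifold. For $n\ge3$ we show that such a space need not carry a nonzero integral $n$-cycle, even if it is oriented, geodesic and Ahlfors regular. By controlling size instead of mass, we nevertheless obtain an approximation by Riemannian manifolds with a sharp volume bound, and Lipschitz–volume rigidity with no assumption on the degree.

## 1. Introduction and notation

The problem of the metric fundamental class asks whether a closed oriented manifold, equipped with an arbitrary distance of finite Hausdorff measure, can be regarded as an integral current. For a Riemannian manifold this current is the integration of $n$-forms. In a metric space one looks for it among the currents of Ambrosio and Kirchheim [1].

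Surfaces are well understood. Ntalampekos and Romney [17] proved that a length surface of finite area is a Gromov–Hausdorff limit of homeomorphic polyhedral surfaces with bounded area. Basso, Marti and Wenger [4] constructed the fundamental class for surfaces, and in every dimension for linearly locally contractible spaces. Marti [14] weakened the contractibility assumption to one holding almost everywhere, and also treated non-orientable manifolds and manifolds with boundary. For spaces of finite Nagata dimension, Marti and Soultanis [15] showed that the existence of the class is equivalent to a bound on local indices, and also to an approximation by manifolds with controlled volume. As far as we know, it has remained open whether finite measure alone gives the class, or the approximation, when $n\geq3$.

A related question was raised by Basso, Creutz and Soultanis [3]: must a $1$-Lipschitz map from such a space onto a Riemannian manifold of the same volume be an isometry? Meier and Ntalampekos [16] proved this for surfaces. Marti [13] proved it in all dimensions for maps of nonzero degree between oriented manifolds.

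In this paper we answer these questions in every dimension. Our starting point is an idea from Plateau's problem, due to Feuvrier [9] and developed by Fang, Feuvrier and Liu [7]. Using grids adapted to its tangent planes, one can deform a set into a polyhedron with almost no increase of Hausdorff measure. A Čech homology class then becomes a polyhedral cycle whose *size* is controlled, although its multiplicities are not. We show that this control is enough for approximation modulo 2 and for rigidity. We also show that it cannot be improved to a control of the mass.

We write $\omega_n$ for the volume of the Euclidean unit ball and $\mathbf U(x,r)$ for an open ball. The Hausdorff measure $\mathcal H^n$ is normalized to agree with Lebesgue measure in $\mathbb R^n$. A *metric $n$-manifold* is a metric space $X$ with $\mathcal H^n(X)<\infty$ which is homeomorphic to a closed connected $n$-manifold. It is *Ahlfors regular* if $C^{-1}r^n\le\mathcal H^n(\mathbf U(x,r))\le Cr^n$ for all $x$ and all $0<r\le\operatorname{diam}X$. An *$\varepsilon$-isometry* is a map which changes distances by at most $\varepsilon$ and has $\varepsilon$-dense image.

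An *integral $n$-cycle* is an integral $n$-current $T$ in the sense of [1] with $\partial T=0$, and $\mathsf M(T)$ denotes its mass. A *metric fundamental class* of an oriented $X$ is an integral $n$-cycle with $\|T\|\le C\mathcal H^n$ which computes the degree of Lipschitz maps to oriented $n$-manifolds. In particular it is nonzero.

**Theorem 1.1.** *Let $n\ge3$ and let $M$ be a closed connected oriented smooth $n$-manifold. There is a geodesic, Ahlfors regular metric $n$-manifold $X$, homeomorphic to $M$, with the following properties.*

1. *The only integral $n$-cycle in $X$ is $0$. In particular, $X$ has no metric fundamental class.*
2. *If $W_j$ are closed connected oriented Riemannian $n$-manifolds and $q_j:W_j\to X$ are continuous $\varepsilon_j$-isometries of nonzero degree with $\varepsilon_j\to0$, then $\operatorname{vol}(W_j)\to\infty$.*

So the theorem of [17] does not extend to $n\ge3$ with approximating homeomorphisms. It does extend if one gives up the topological type and the orientability of the approximating manifolds.

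**Theorem 1.2.** *Let $X$ be a geodesic metric $n$-manifold, $n\ge2$. For every $\varepsilon>0$ there are a closed connected Riemannian $n$-manifold $W$ and a continuous $\varepsilon$-isometry $q:W\to X$ of degree one modulo $2$ such that*
$$\operatorname{vol}(W)\le\frac{2^n}{\omega_n}\,\mathcal H^n(X)+\varepsilon .$$
*The constant $2^n/\omega_n$ is optimal.*

For rigidity the domain need not be a manifold, and the exact condition is homological. We denote Čech homology by $\check{\mathsf H}_*$.

**Theorem 1.3.** *Let $M$ be a closed connected Riemannian $n$-manifold, let $X$ be a compact metric space with $\mathcal H^n(X)=\operatorname{vol}(M)$, and let $f:X\to M$ be $1$-Lipschitz and surjective. The following are equivalent.*

1. *$\check{\mathsf H}_n(X;G)\ne0$ for some abelian group $G$.*
2. *$f$ maps the support of the measure $\mathcal H^n$ on $X$ isometrically onto $M$.*

*In particular, if $X$ is a metric $n$-manifold, orientable or not, then $f$ is an isometry.*

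The paper is arranged as follows. Section 2 contains a version of the deformation theorem of [7, 9] in which the transversal directions can be prescribed. It is the main tool for Theorems 1.2 and 1.3. In Section 3 we bound degrees by the mass of an integral cycle. In Section 4 we construct uniformly Ahlfors regular $3$-spheres with $1$-Lipschitz maps of arbitrarily large degree. The three theorems are proved in Section 5.

## 2. Deformation into polyhedra

In this section $E$ is a normed space of dimension $N>n$, we put $k=N-n$, and $\mathcal H^n$ is computed with the norm. Following [7, 9], we adapt grids to tangent planes and discard the unrectifiable part by the projection theorem. We estimate the result by averaging over translations and counting intersections, as in White's deformation theorem [19]. This removes the need for any bound on the shape of the cells.

A *complex* is a locally finite family $\mathcal K$ of compact convex polytopes, called cells, whose relative interiors partition $E$, and such that the relative boundary of each cell is a union of cells. The barycentres of increasing chains of cells span the simplices of a triangulation $\mathcal K'$. For a $k$-cell $\sigma$, the *dual cell* $\sigma^*$ is the union of the simplices whose chain starts with $\sigma$. It is an $n$-disc which crosses $\sigma$ at one point and meets no other $k$-cell.

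For compact $Y\subseteq E$, the group $\check{\mathsf H}_n(Y;G)$ is the inverse limit of the homology groups of the neighbourhoods of $Y$. If $\partial\sigma\cap Y=\emptyset$, a class $a\in\check{\mathsf H}_n(Y;G)$ therefore has an intersection number $a\cdot\sigma\in G$, defined up to sign. For a polyhedral $n$-chain $z$ we put $\mathsf{Size}(z)=\mathcal H^n(\operatorname{spt}z)$.

**Lemma 2.1.** *Suppose that the $(k-1)$-skeleton of $\mathcal K$ misses the compact set $Y$. Then there are a compact polyhedron $P$ of dimension at most $n$, contained in the union of the cells which meet $Y$, and a continuous map $\varphi:Y\to P$ such that:*

1. *$y$ and $\varphi(y)$ always lie in a common cell;*
2. *each $n$-simplex of $P$ lies in $\sigma^*$ for some $k$-cell $\sigma$ which meets $Y$;*
3. *for $a\in\check{\mathsf H}_n(Y;G)$, the cycle $\varphi_*a$ has coefficient $\pm a\cdot\sigma$ on $\sigma^*$.*

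*Proof.* Let $L$ be the union of the $(k-1)$-skeleton and the $k$-cells which miss $Y$. It is a full subcomplex of $\mathcal K'$. Hence $E\setminus L$ retracts, along segments inside simplices, onto the subcomplex spanned by the remaining vertices. Let $\varphi$ be the restriction of this retraction to $Y$, and let $P$ be the smallest subcomplex containing $\varphi(Y)$. This gives (1) and (2).

The segments avoid the $(k-1)$-skeleton, so $a$ and $\varphi_*a$ have the same intersection number with each $k$-cell. This gives (3). ∎

Let $e=(e_1,\dots,e_N)$ be a basis of $E$. We denote by $\mathcal G(e,\ell)$ the grid cut out by the hyperplanes on which a coordinate belongs to $\ell\mathbb Z$. For a set $I$ of $n$ indices, let $\pi_I$ be the coordinate projection onto $E_I=\operatorname{span}\{e_i:i\in I\}$. A $k$-cell has *type $I$* if it is parallel to $\ker\pi_I$. For Borel sets $A$ put
$$c^e_I(A)=\int_{E_I}\#\big(A\cap\pi_I^{-1}(t)\big)\,d\mathcal H^n(t),\qquad c^e(A)=\sum_Ic^e_I(A).$$
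By [8, 2.10.11] we have $c^e(A)\le C_e\mathcal H^n(A)$.

**Lemma 2.2.** *Let $\mathcal H^n(A)<\infty$, and let $b$ be a random vector which is uniformly distributed modulo the lattice $\ell\bigoplus\mathbb Ze_i$. Consider the sum of $\mathcal H^n(\sigma^*)$ over the cells $\sigma$ of type $I$ in $\mathcal G(e,\ell)+b$ which meet $A$. Its expectation is at most $c_I^e(A)$.*

*Proof.* Since $\mathcal H^{n+1}(A)=0$, the $(k-1)$-skeleton almost surely misses $A$. The number of cells in the sum is then at most $\sum_t\#(A\cap\pi_I^{-1}(t))$, where $t$ runs over $\pi_I(b)+\ell\bigoplus_{i\in I}\mathbb Ze_i$. Each dual cell is a translate of a fundamental domain of this lattice in $E_I$. Integrating over $b$ gives the claim. ∎

**Lemma 2.3.** *There is $c=c(E,n)>0$ such that a polyhedral $n$-cycle $z$ with coefficients in any abelian group, and with $\mathsf{Size}(z)<c\delta^n$, bounds in the $\delta$-neighbourhood of its support.*

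*Proof.* Take a grid whose largest cells have diameter $\delta/2$. If $c$ is small, Lemma 2.2 gives a translate in which no $k$-cell meets $\operatorname{spt}z$. Lemma 2.1 then deforms $z$ into a polyhedron of dimension less than $n$. ∎

Let $Y\subseteq E$ be compact with $\mathcal H^n(Y)<\infty$. Write $Y=Y_{rec}\sqcup Y_{irr}$ for its decomposition into rectifiable and purely unrectifiable Borel parts. A *transversal field* is a Borel map $V$, defined on a Borel set $Y_0\subseteq Y_{rec}$ of full measure, which takes countably many values and satisfies $V(y)\oplus\operatorname{Tan}(Y_{rec},y)=E$. Such fields always exist. We call a $k$-cell $\sigma$ *regular* if every $y\in\sigma\cap Y$ belongs to $Y_0$ and $V(y)$ is parallel to $\sigma$.

**Theorem 2.4.** *For every transversal field and every $\varepsilon>0$ there is a complex with cells of diameter less than $\varepsilon$, whose $(k-1)$-skeleton misses $Y$, and whose $k$-cells satisfy*
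$$\sum_{\sigma\cap Y\ne\emptyset}\mathcal H^n(\sigma^*)\le\mathcal H^n(Y_{rec})+\varepsilon,\qquad\sum_{\sigma\text{ not regular}}\mathcal H^n(\sigma^*)\le\varepsilon.\tag{2.1}$$

*Proof.* Fix $\eta>0$. We first choose the bases. By the Besicovitch–Federer theorem [8, 3.3.13], almost every projection of rank $n$ maps $Y_{irr}$ to a null set. So there is a basis $e^0$ with $c^{e^0}(Y_{irr})=0$.

Let $V$ be a value of the field and let $T$ be a complementary $n$-plane. Take a basis $e$ whose first $n$ vectors span $T$ and whose last $k$ vectors span $V$, and put $I_0=\{1,\dots,n\}$. On $T$ the Jacobian of $\pi_{I_0}$ is $1$, and those of the other $\pi_I$ vanish. By the area formula,
$$c^e_{I_0}(A)\le(1+\eta)\mathcal H^n(A),\qquad\sum_{I\ne I_0}c^e_I(A)\le\eta\,\mathcal H^n(A)\tag{2.2}$$
for every Borel set $A\subseteq Y_0$ whose tangent planes are close enough to $T$.

Countably many such sets cover $Y_0$. Hence we can find disjoint Borel sets $A_1,\dots,A_s\subseteq Y_0$ and bases $e^1,\dots,e^s$ such that:

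- on $A_i$ the field is constant, equal to the span of the last $k$ vectors of $e^i$;
- (2.2) holds for $A_i$ and $e^i$;
- the set $A_0=Y\setminus\bigcup_{i\ge1}A_i$ satisfies $c^{e^0}(A_0)\le\eta$.

Choose compact sets $C_i\subseteq A_i$, $0\le i\le s$, such that $R=Y\setminus\bigcup C_i$ satisfies $\sum_ic^{e^i}(R)\le\eta$.

Next we build the complex. Fix a coarse cubical grid such that no closed cube meets two of the $C_i$, and such that its walls meet $Y$ in an $\mathcal H^n$-null set. Assign the basis $e^i$ to the cubes which meet $C_i$, and $e^0$ to all others.

For small $\ell$, cut each relatively open face of the coarse grid, of any dimension, by the hyperplanes of $\mathcal G(e,\ell)$ for all bases $e$ assigned to cubes containing that face. The closures of the pieces form a complex $\mathcal K$, because the boundary faces of a face are cut by at least the same hyperplanes.

In what follows $C$ denotes constants independent of $\ell$. The cells have diameter at most $C\ell$, and a ball of radius $\ell$ meets at most $C$ of them. Hence $\mathcal H^n(\sigma^*)\le C\ell^n$.

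Let $b=b_0+\dots+b_s$, where the $b_i$ are independent and $b_i$ is uniform in an $N$-cell of $\mathcal G(e^i,\ell)$ containing $0$. Then $\|b\|\le C\ell$, the density of $b$ is at most $C\ell^{-N}$, and $b$ is uniform modulo each of the lattices. Almost surely the $(k-1)$-skeleton of $\mathcal K+b$ misses $Y$. Let $S_1,S_2$ be the two sums in (2.1) for $\mathcal K+b$.

Let $Y_\ell$ be the part of $Y$ within $C\ell$ of the walls, with $C$ large. For any set $A$ and any $k$-cell $\sigma$, covering $A$ by small sets shows that the difference set $A-\sigma$ has volume at most $C\ell^k\mathcal H^n(A)$. So the probability that $\sigma+b$ meets $Y_\ell$ is at most
$$C\ell^{-n}\,\mathcal H^n\big(Y_\ell\cap(\sigma+\mathbf U(0,C\ell))\big).$$
The cells which meet $Y_\ell$ thus contribute at most $C\mathcal H^n(Y_\ell)$ to either expectation. This is less than $\eta$ for small $\ell$.

Near a point of $Y\setminus Y_\ell$ the complex is a translated grid, so Lemma 2.2 applies in each coarse cube. The remaining cells which meet $R$ or $C_0$ contribute at most $2\eta$. Every other cell which meets $Y$ does so only in one $C_i$ with $i\ge1$, and it is regular if it has type $I_0$. By (2.2),
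$$\mathbb E S_1\le(1+2\eta)\mathcal H^n(Y_{rec})+3\eta,\qquad\mathbb ES_2\le\eta\,\mathcal H^n(Y_{rec})+3\eta.$$

Put $\Lambda=(\mathcal H^n(Y_{rec})+\varepsilon)/\varepsilon$. If $\eta$ is small, some admissible $b$ satisfies $S_1+\Lambda S_2\le\mathcal H^n(Y_{rec})+\varepsilon$. This implies both inequalities in (2.1). ∎

## 3. Currents and degree

Let $X$ be an oriented metric $n$-manifold. For an open set $U\subseteq X$, a continuous map $f:X\to\mathbb R^n$ and $y\notin f(\partial U)$, let $\deg(f,U,y)$ be the Brouwer degree. Put
$$\Delta(X)=\sup\int_{\mathbb R^n\setminus f(\partial U)}|\deg(f,U,y)|\,dy,$$
where the supremum is over all $U$ and all $f$ with $1$-Lipschitz coordinates. The relation between cycles and degrees is also central in [4, 15].

**Lemma 3.1.** *If $T$ is a nonzero integral $n$-cycle in $X$, then $\Delta(X)\le\mathsf M(T)$.*

*Proof.* For a Lipschitz map $g:X\to S^n$, the constancy theorem gives $g_\sharp T=d(g)[\![S^n]\!]$ with $d(g)\in\mathbb Z$. Homotopic Lipschitz maps are joined by a Lipschitz homotopy. Along it $d$ is continuous, by the continuity axiom for currents, and hence constant.

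By Hopf's theorem [11, Chapter VIII], maps $X\to S^n$ are classified up to homotopy by their degree. Fix a Lipschitz map $g_1$ of degree one. Every $g$ is homotopic to the composition of $g_1$ with a smooth self-map of $S^n$ of degree $\deg g$. Therefore $d(g)=c\deg g$, where $c=d(g_1)$.

Let $f$ and $U$ be as in the definition of $\Delta(X)$. The current $f_\sharp(T\llcorner U)$ is given by an integrable function $\theta$ with $\int|\theta|\le\mathsf M(T)$. Take a closed ball $B$ disjoint from $f(\partial U)$. Take a Lipschitz map $\kappa:\mathbb R^n\to S^n$ which sends the complement of $B$ to a point $p$, and is an orientation preserving diffeomorphism from the interior of $B$ onto $S^n\setminus\{p\}$.

The map $g$ equal to $\kappa\circ f$ on $U$ and to $p$ elsewhere is Lipschitz. Its degree is $\deg(f,U,y)$ for $y\in B$, and $g_\sharp T=\kappa_\sharp f_\sharp(T\llcorner U)$. We conclude that
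$$\theta(y)=c\,\deg(f,U,y)\quad\text{for a.e. }y\notin f(\partial U).$$

It remains to see that $c\neq0$. Suppose $c=0$. Then $T(1_U,f_1,\dots,f_n)=\int\theta=0$ whenever $\mathcal H^n(\partial U)=0$. Such open sets are closed under finite intersections, and they generate the Borel sets since $\mathcal H^n(X)<\infty$. So the measure $A\mapsto T(1_A,f_1,\dots,f_n)$ vanishes for every $f$, which means $T=0$. ∎

**Lemma 3.2.** *If $W_j$ and $q_j:W_j\to X$ are as in Theorem 1.1(2), then $\Delta(X)\le\liminf\operatorname{vol}(W_j)$.*

*Proof.* Given $f$ and $U$, define $f^j:W_j\to\mathbb R^n$ by
$$f^j_i(w)=\min_{w'}\big(f_i(q_j(w'))+d(w,w')\big).$$
Each coordinate is $1$-Lipschitz and lies within $\varepsilon_j$ of $f_i\circ q_j$. If $\operatorname{dist}(y,f(\partial U))>\sqrt n\,\varepsilon_j$, it follows that
$$\deg(f^j,q_j^{-1}(U),y)=\deg q_j\cdot\deg(f,U,y).$$
The Jacobian of $f^j$ is at most $1$ in absolute value. The area formula and Fatou's lemma give the claim. ∎

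## 4. Branched covers

We construct spheres whose Hausdorff measure does not record multiplicities, by branching along curves which carry almost all of the measure. A single cover branched along a set of positive volume was used by Guo and Williams [10] in their study of branch sets of quasiregular maps. Each double cover can double the Ahlfors constant. The point of this section is to iterate in such a way that any given ball suffers this loss at most twice.

### 4.1. One double cover

An *unknot* in a topological $3$-sphere is the image of a great circle under a homeomorphism from $S^3$. A Cantor set in $\mathbb R^3$ is *tame* if a homeomorphism of $\mathbb R^3$ takes it into a line. We use two results of Bing [5]:

- A Cantor set is tame if it can be covered by the interiors of finitely many disjoint $3$-cells of arbitrarily small diameter.
- A Cantor set which is a countable union of tame Cantor sets is tame.

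By the first result, Cantor subsets of an unknot are tame, and so are products of three Cantor subsets of $\mathbb R$.

**Lemma 4.1.** *Let $\mu$ be a finite Borel measure on $S^3$, and let $F\subseteq S^3$ be closed and nowhere dense. Let $\lambda:S^3\to[0,1]$ be continuous, and suppose that $Z=\{\lambda=0\}$ lies in an unknot and is nowhere dense in it. For every $\varepsilon>0$ there is an unknot $\Gamma\supseteq Z$ such that $\Gamma\cap F$ is nowhere dense in $\Gamma$ and*
$$\mu(\{\lambda\le s\}\setminus\Gamma)\le\varepsilon s^3\quad\text{for all }s>0.\tag{4.1}$$

*Proof.* Use stereographic coordinates whose pole is not an atom of $\mu$ and is not on the given unknot. Enlarge $Z$ to a Cantor subset $Z'$ of that unknot.

A finite measure on $\mathbb R$ is carried by a Cantor set up to an arbitrarily small error. Applying this to the sum of the three marginals of $\mu$, we find Cantor sets $T_i\subseteq\mathbb R$ with $\mu(S^3\setminus T_i^3)\le\varepsilon8^{-i-2}$ for $i\ge0$. Choose a relatively open and closed subset $C_i$ of $T_i^3$ with
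$$T_i^3\cap\{2^{-i-1}\le\lambda\le2^{-i}\}\subseteq C_i\subseteq\{\lambda<2^{1-i}\}.$$

The set $C=Z'\cup\bigcup C_i$ is compact, since the $C_i$ accumulate only on $Z$. It has no isolated points, and it has dimension zero by the countable sum theorem [11]. So it is a Cantor set, and it is tame by Bing's second result. Hence it lies on an unknot $\Gamma_0$. Summing over those $i$ with $2^{-i-1}\le s$ shows that (4.1) holds for every set $\Gamma\supseteq C$.

The homeomorphisms of $S^3$ which fix $C$ pointwise form a Baire space. For each $p\notin C$, those with $h(p)\notin F$ form an open dense subset. Choose $h$ with this property for all $p$ in a countable dense subset of $\Gamma_0\setminus C$, and put $\Gamma=h(\Gamma_0)$. ∎

Let $(X,d)$ be a geodesic $3$-sphere and let $\Gamma\subseteq X$ be an unknot. Choose a homeomorphism $h:S^3\to X$ which takes the circle $\{z_1=0\}$ in $S^3\subseteq\mathbb C^2$ to $\Gamma$. Put $X'=S^3$ and
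$$q(z_1,z_2)=h(z_1^2/|z_1|,z_2),\qquad\tau(z_1,z_2)=(-z_1,z_2),$$
with $q$ extended continuously to $z_1=0$. Thus $q:X'\to X$ is the double cover branched along $\Gamma$. It is open, and has degree $2$ for a suitable orientation. Let $d'(x,x')$ be the infimum of the lengths of $q\circ\gamma$ over paths $\gamma$ from $x$ to $x'$, and put $D(x)=d'(x,\tau x)$.

**Lemma 4.2.** *The distance $d'$ is geodesic and induces the topology of $S^3$. The map $q$ is $1$-Lipschitz, and is a local isometry off $q^{-1}(\Gamma)$. The function $D$ is $2$-Lipschitz and vanishes exactly on $q^{-1}(\Gamma)$. For $B'=\mathbf U(x,r)$ and $B=\mathbf U(q(x),r)$ we have*
$$\mathcal H^3(B)\le\mathcal H^3(B')\le\mathcal H^3(B)+\mathcal H^3(B\setminus\Gamma),\tag{4.2}$$
*with equality on the left if $D(x)\ge2r$.*

*Proof.* Every path in $X$ lifts from any point over its origin. Indeed, choose a lift on each maximal interval on which the path avoids $\Gamma$, and use the unique preimage elsewhere. Lifting geodesics gives
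$$d(q(x),q(x'))=\min\{d'(x,x'),d'(x,\tau x')\}.$$
Since $\tau$ preserves $d'$, we get $d'(x,x')=d(q(x),q(x'))$ whenever $q(x)\in\Gamma$.

If $q(x)\notin\Gamma$, a small ball about $q(x)$ is evenly covered. Then $q$ preserves distances near $x$, and $D(x)>0$. Hence $d'$ is a finite metric and the identity $S^3\to(X',d')$ is continuous. By compactness it is a homeomorphism. By its definition $d'$ is a length metric, so it is geodesic. The assertions on $D$ follow.

As $q$ is an isometry on $q^{-1}(\Gamma)$ and a local isometry elsewhere,
$$\mathcal H^3(A)=\int_X\#(A\cap q^{-1}(y))\,d\mathcal H^3(y)$$
for Borel sets $A\subseteq X'$. Since $q(B')=B$, this gives (4.2). Finally, if both $x'$ and $\tau x'$ lie in $B'$, then
$$D(x)\le d'(x,\tau x')+d'(\tau x',\tau x)<2r.$$
So $q$ is injective on $B'$ when $D(x)\ge2r$. ∎

### 4.2. Towers

**Proposition 4.3.** *For every $m\geq1$ and $0<\varepsilon<1$ there are a geodesic $3$-sphere $X_m$ and a $1$-Lipschitz map $p_m$ of degree $2^m$ from $X_m$ onto the round sphere $S^3$ such that:*

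1. *$\mathcal H^3(X_m)\le\operatorname{vol}(S^3)+\varepsilon$;*
2. *$X_m$ is Ahlfors regular, and its Ahlfors constant and diameter are bounded by an absolute constant;*
3. *$p_m$ is a local isometry on an open dense set.*

*Proof.* Let $X_0=S^3$ and $\varepsilon_j=2^{-j-1}\varepsilon$. Suppose that the double covers $X_j\to\dots\to X_0$ have been constructed. Let $D_i$ be the function of Lemma 4.2 for $X_i\to X_{i-1}$, pulled back to the higher levels.

On $X_j$, let $F_j$ be the set where at least one of $D_1,\dots,D_j$ vanishes. It is closed, and it is nowhere dense because the covers are open maps. Let $\lambda_j$ be the minimum of $1$ and the second smallest of the numbers $D_1,\dots,D_j$. For $j\le1$ we put $\lambda_j=1$. The function $\lambda_j$ is $2$-Lipschitz.

Assume inductively that $Z_j=\{\lambda_j=0\}$ is a nowhere dense subset of an unknot. Apply Lemma 4.1 to $\mathcal H^3$, $F_j$, $\lambda_j$ and $\varepsilon_j$. Let $q:X_{j+1}\to X_j$ be the cover branched along the resulting unknot $\Gamma_j$. Since $Z_j\subseteq\Gamma_j\cap F_j$, we have
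$$Z_{j+1}=q^{-1}(\Gamma_j\cap F_j).$$
This is a nowhere dense subset of the unknot $q^{-1}(\Gamma_j)$, so the induction continues.

Let $p_m$ be the composition of the covers. It is a local isometry off $F_m$. By (4.1) with $s=1$, the step from $X_j$ to $X_{j+1}$ adds at most $\varepsilon_j$ to the total measure. This proves (1) and (3).

For (2), fix $x\in X_m$ and $r>0$. Let $x_j$ be the image of $x$ in $X_j$, and put $v_j=\mathcal H^3(\mathbf U(x_j,r))$. Call $j$ *active* if $D_{j+1}(x)<2r$. If $j$ is not active, then $v_{j+1}=v_j$. For the first two active indices we use $v_{j+1}\le2v_j$.

At any later active index, two of $D_1(x),\dots,D_j(x)$ are less than $2r$. Thus $\lambda_j<4r$ on $\mathbf U(x_j,r)$, and (4.1) and (4.2) give $v_{j+1}\le v_j+64\varepsilon_jr^3$. Altogether,
$$v_0\le v_m\le4v_0+64r^3.$$
The lower bound and (1) bound the number of disjoint unit balls in $X_m$. Since $X_m$ is geodesic, they also bound its diameter. This proves (2). ∎

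**Remark 4.4.** The inequality $|\deg f|\operatorname{vol}(M)\le\mathcal H^n(X)$ for $1$-Lipschitz maps $f:X\to M$ therefore fails for metric $3$-manifolds, by an arbitrarily large factor. It fails even when $\mathcal H^3(X)$ is arbitrarily close to the value assumed in Theorem 1.3.

## 5. Metric manifolds

*Proof of Theorem 1.1.* By Lemmas 3.1 and 3.2 it is enough to construct $X$ with $\Delta(X)=\infty$.

We first modify the closed unit ball $B\subseteq\mathbb R^3$. For $i\ge1$ put $a_i=(2^{-i},0,0)$ and $r_i=2^{-i}/100$. Scale the space $X_{4i}$ of Proposition 4.3 by $r_i$. In a region where it is round, remove an open geodesic ball much smaller than that region, and call the remainder $K_i$. By the generalized Schoenflies theorem, $K_i$ is a closed $3$-cell. Its boundary is a round sphere of some radius $s_i<r_i/10$.

Put $K_0=B\setminus\bigcup\mathbf U(a_i,s_i)$. Glue each $K_i$ isometrically to $K_0$ along the corresponding sphere, and give the result $B'$ its length metric. Since $\operatorname{diam}K_i\le Cr_i$, the space $B'$ is homeomorphic to $B$, by a map which is the identity near $\partial B$.

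A path which leaves a piece $K_i$, $i\ge0$, through one of the gluing spheres and then returns does so through the same sphere. That part of the path can be replaced by an arc on the sphere, at the cost of a bounded factor in length. The same replacement works for paths which cross a removed ball. Hence on each piece the distance of $B'$ is uniformly comparable to the original one, and the pieces are uniformly Ahlfors regular.

A ball of radius $r$ in $B'$ meets at most one piece $K_i$ with $i\geq1$ and $r_i>r$. The pieces with $r_i\le r$ have total measure at most $Cr^3$. This gives the upper Ahlfors bound. For the lower bound, use the piece containing the centre, unless that piece is some $K_i$ with $i\ge1$ and $r>2\operatorname{diam}K_i$. In that case the ball contains a ball of radius $r/2$ centred in $K_0$. So $B'$ is Ahlfors regular.

Let $\Sigma$ be the unit sphere of dimension $n-3$, or a point if $n=3$. Embed $B\times\Sigma$ smoothly in a chart of $M$, and choose a Riemannian metric on $M$ which is the product metric near it. Replace $B\times\Sigma$ by $B'\times\Sigma$, and let $X$ be the resulting length space. It is geodesic and homeomorphic to $M$. It is Ahlfors regular, because this property is preserved by products and is local on compact spaces.

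Choose an open hemisphere in $r_iS^3$ whose closure misses the image of the removed ball, and let $U_i\subseteq K_i$ be its preimage. Composing with an orthogonal projection gives a proper map from $U_i$ onto a $3$-ball of radius $r_i$, of degree $\pm2^{4i}$. If $n>3$, take the product of this map with the projection of a hemisphere of $\Sigma$ onto the unit ball of $\mathbb R^{n-3}$.

The coordinates of the resulting map are $L$-Lipschitz with $L$ independent of $i$, and they extend to $X$ with the same constant. Therefore $\Delta(X)\ge c\,2^{4i}r_i^3$ for all $i$, with $c>0$. The right side tends to infinity. ∎

*Proof of Theorem 1.2.* Fix a small $\delta>0$ and embed $X$ isometrically in $\ell^\infty$. As $X$ is a compact manifold, it is the image of a retraction $\rho$ of a neighbourhood. Choose $0<\delta'<\delta$ such that $\rho$ is defined on the closed $3\delta'$-neighbourhood of $X$ and moves its points by at most $\delta$.

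By the metric approximation property of $\ell^\infty$, there is a $1$-Lipschitz map $F$ from $X$ into a finite dimensional subspace $E$, with $\dim E>n$, which moves points by at most $\delta'$. Apply Theorem 2.4 and Lemma 2.1 to $Y=F(X)$, with $\delta'$ in place of $\varepsilon$. We obtain a polyhedron $P$ within $2\delta'$ of $X$ such that
$$\mathcal H^n(P)\le\mathcal H^n(X)+\delta.$$
It matters here that no constant depending on $E$ appears. The class $z=(\varphi\circ F)_*[X]\in\mathsf H_n(P;\mathbb Z_2)$ satisfies $\rho_*z=[X]$.

By Thom's theorem [18], every homology class modulo 2 of a finite polyhedron is represented by a closed smooth manifold. Let $\psi:W_0\to P$ represent $z$. We remove its multiplicities by a cancellation familiar from systolic geometry; compare [6].

We may assume that $\psi$ is Lipschitz, and is a trivial smooth covering over a small ball in each $n$-simplex. If there are two sheets over such a ball, remove both and identify their boundaries by means of $\psi$. The result is again a closed manifold, and it represents the same cycle modulo 2. After finitely many steps there is at most one sheet over each ball.

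Now compose $\psi$ with a Lipschitz map $P\to P$, homotopic to the identity, which expands each small ball onto its simplex and sends the rest to the $(n-1)$-skeleton. Then almost every point of $P$ has at most one preimage.

Fix a Riemannian metric $g_0$ on $W_0$. For a seminorm $s$ on a tangent space put $J(s)=\omega_n/\operatorname{vol}_{g_0}\{s\le1\}$, which is continuous in $s$. The area formula [12] gives $\int J(\|d\psi(\cdot)\|)\le\mathcal H^n(P)$. By mollification we replace $\psi$ with a smooth map into $E$, within $\delta'$ of the old one, for which this integral is at most $\mathcal H^n(X)+2\delta$.

Consider the norms $(\|d\psi(v)\|^2+t^2g_0(v,v))^{1/2}$. The ellipsoids of maximal volume in their unit balls define a continuous Riemannian metric, for which $\|d\psi\|\le1$. By Ball's theorem [2], the volume of a symmetric convex body is at most $2^n/\omega_n$ times that of its maximal ellipsoid. Taking $t$ small and approximating from above, we get a smooth metric on $W_0$ with $\|d\psi\|\le1$ and
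$$\operatorname{vol}(W_0)\le\frac{2^n}{\omega_n}\big(\mathcal H^n(X)+3\delta\big).$$
The map $q=\rho\circ\psi$ has degree one modulo 2, so it is onto. On each component of $W_0$ it increases distances by at most $2\delta$.

It remains to add shortcuts. Take a finite $\delta$-dense set $\{w_a\}$ in $W_0$. Its image is $3\delta$-dense in $X$. Whenever $d(q(w_a),q(w_b))\le2\sqrt\delta$, join $w_a$ to $w_b$ by an interval of length $d(q(w_a),q(w_b))+2\delta$. Extend $q$ over this interval along a geodesic, and call the resulting length space $W_1$.

Along a path in $W_1$, each arc in $W_0$ is shorter than the distance between the images of its ends by at most $2\delta$. Each complete interval is longer than that distance by $2\delta$. So $q$ still increases distances by at most $2\delta$.

Conversely, given two net points, divide a geodesic between their images into at most $1+\delta^{-1/2}\operatorname{diam}X$ arcs of length at most $\sqrt\delta$. Replace the division points by images of net points within $3\delta$. This gives a chain of intervals, with an error of at most $8\delta$ for each arc. Every point of $W_1$ is within $2\sqrt\delta$ of the net, so $q$ is a $C\sqrt\delta$-isometry, where $C$ depends only on $\operatorname{diam}X$.

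Finally, move the ends of the intervals slightly apart, and replace the intervals by thin tubes $S^{n-1}\times[0,1]$. Since $n\ge2$, this changes the volume and the distances as little as we wish. We obtain a closed connected Riemannian manifold $W$ and a continuous $\delta$-isometry $W\to W_1$ which sends $[W]$ to $[W_0]$. Composing with $q$ and taking $\delta$ small gives the required map.

To see that the constant is optimal, let $X=\mathbb R^n/\mathbb Z^n$ with the maximum norm, so that $\mathcal H^n(X)=\omega_n/2^n$. Divide $X$ into $2^n$ open cubes $U$ of side $1/2$. On each cube the coordinates are $1$-Lipschitz. The proof of Lemma 3.2, with degrees modulo 2, gives $\operatorname{vol}(q^{-1}(U))\ge2^{-n}-o(1)$ as $\varepsilon\to0$. Hence $\operatorname{vol}(W)\ge1-o(1)$. ∎

*Proof of Theorem 1.3.* If (2) holds, then $f$ has a continuous section. So $\check{\mathsf H}_n(X;\mathbb Z_2)\neq0$, which is (1).

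Now let $0\ne a\in\check{\mathsf H}_n(X;G)$. For every Borel set $B\subseteq M$ we have $\mathcal H^n(f^{-1}(B))\ge\operatorname{vol}(B)$. The same holds for the complement of $B$, and so
$$\mathcal H^n(f^{-1}(B))=\operatorname{vol}(B).\tag{5.1}$$
Since $\int_M\#f^{-1}(x)\,dx\le\mathcal H^n(X)$, almost every fibre of $f$ is a single point.

We first prove that $f_*a\ne0$. Embed $M$ smoothly in $\mathbb R^p$, take a dense sequence $(x_i)$ in $X$, and put
$$F=(f,d(x_1,\cdot),\dots,d(x_s,\cdot)),\qquad Y=F(X)\subseteq M\times\mathbb R^s.$$
The space $X$ is the inverse limit of these sets. By continuity of Čech homology we can fix $s$ such that $a'=F_*a$ is nonzero. Then the image of $a'$ is nonzero in the $2\delta$-neighbourhood of $Y$, for some $\delta>0$.

Let $\operatorname{pr}:Y\to M$ be the projection. By (5.1), preimages under $\operatorname{pr}$ of null sets are $\mathcal H^n$-null. Consequently $Y_{rec}$ contains a Borel set $Y_0$ of full measure such that, for each $y\in Y_0$:

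- the differential of $\operatorname{pr}$ is injective on the tangent plane at $y$, by the area formula;
- $y$ is the only point of $Y$ over $\operatorname{pr}(y)$.

Choose $\delta_0>0$, a finite Borel partition $\{M_i\}$ of $M$, and linear maps $\pi_i:\mathbb R^p\to\mathbb R^n$, such that $\pi_i$ is a chart on the part of $M$ within Euclidean distance $\delta_0$ of $M_i$. Then
$$V(y)=\ker\pi_i\times\mathbb R^s\quad\text{for }\operatorname{pr}(y)\in M_i$$
is a transversal field. Apply Theorem 2.4 with $\varepsilon<\min\{\delta_0,\delta,c\delta^n\}$, where $c$ is the constant of Lemma 2.3.

Suppose that $f_*a=0$. Let $\sigma$ be a regular cell containing a point $y\in Y$, with $\operatorname{pr}(y)\in M_i$. The map $\pi_i\circ\operatorname{pr}$ is constant on $\sigma\cap Y$, so $\sigma\cap Y=\{y\}$. The number $a'\cdot\sigma$ is therefore the local degree of $a'$ at $y$ under $\pi_i\circ\operatorname{pr}$.

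Since $\pi_i$ is a chart and $y$ is a whole fibre of $\operatorname{pr}$, excision identifies this local degree with the image of $f_*a$ in
$$\mathsf H_n(M,M\setminus\{\operatorname{pr}(y)\};G)\cong G.$$
Thus $a'\cdot\sigma=0$ for every regular cell. By Lemma 2.1 and (2.1), the cycle $\varphi_*a'$ has size at most $\varepsilon$. By Lemma 2.3 it bounds in the $2\delta$-neighbourhood of $Y$, where it is homologous to $a'$. This contradicts the choice of $\delta$, so $f_*a\ne0$.

Now let $u:X\to\mathbb R$ be $1$-Lipschitz, and put $Y'=(f,u)(X)\subseteq M\times\mathbb R$. We claim that $Y'$ separates the two ends of $M\times\mathbb R$. If not, a properly embedded line, vertical near both ends, misses $Y'$. Its intersection number with $(f,u)_*a$ is then zero. But this number is the image of $f_*a$ under $\mathsf H_n(M;G)\to\mathsf H_n(M,M\setminus\{x\};G)$, and that map is injective because $M$ is connected. This proves the claim.

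Let $\Omega$ be the component of the complement of $Y'$ which contains the lower end. For almost every $x\in M$, the line $\{x\}\times\mathbb R$ meets $Y'$ in a single point $(x,\bar u(x))$. So $\Omega$ agrees almost everywhere with the subgraph of $\bar u$.

Since $\partial\Omega\subseteq Y'$ has finite measure, $\Omega$ has finite perimeter [8, 4.5.11]. The Gauss–Green formula and (5.1) give, for open $B\subseteq M$,
$$|D\bar u|(B)\le\mathcal H^n(Y'\cap(B\times\mathbb R))\le2^{n/2}\operatorname{vol}(B).$$
Thus $\bar u$ has a Lipschitz representative, and its graph lies in $Y'$. By (5.1) we have $u=\bar u\circ f$ almost everywhere. By continuity this holds on the support $X_0$ of $\mathcal H^n$.

Give $M\times\mathbb R$ the maximum of the two distances. Then $(f,u)$ is $1$-Lipschitz, and the area formula [12] for the graph of $\bar u$ yields
$$\operatorname{vol}(M)=\mathcal H^n(X)\ge\int_M\frac{\omega_n}{\operatorname{vol}\{v\in T_xM:|v|\le1,\ |d\bar u(v)|\le1\}}\,dx.$$
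The integrand is at least $1$, and it exceeds $1$ where $|d\bar u|>1$. Hence $\bar u$ is $1$-Lipschitz.

For $x,x'\in X_0$, the choice $u=d(x,\cdot)$ now gives $d(x,x')\le d(f(x),f(x'))$. So $f$ is isometric on $X_0$. The set $f(X_0)$ is closed and has full measure, so it is $M$. This proves (2).

Finally, a metric $n$-manifold satisfies (1) with $G=\mathbb Z_2$. Its nonempty open subsets have topological dimension $n$, and hence positive $\mathcal H^n$-measure [11, Chapter VII]. So $X_0=X$ in this case. ∎
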